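\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
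\newtheorem{example}[theorem]{Example}

\title{Special Lagrangian Singularity Models\\ for Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which asymptotically conical special Lagrangians model finite-time singularities of Lagrangian mean curvature flow. In every dimension $n\geq 2$, a non-flat asymptotically conical special Lagrangian in $\C^n$ is the Type II blowup of an exact, almost-calibrated flow in a ball if and only if it is exact. No symmetry, stability or integrability is assumed. In $\C^2$ this classifies all static Type II blowups of exact flows.

Under a commensurability condition on the asymptotics, we realise the same models by complete flows in $\C^n$, and by closed flows in any Calabi-Yau manifold. These flows have prescribed polynomial blowup rates, and can be taken to have bounded mean curvature. The condition holds for planar ends when $n\geq3$, and for a single end when $n=2$. Examples include singularities which absorb arbitrary genus, and a singularity with a continuum of geometrically distinct Type II blowups.
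\end{abstract}

\tableofcontents

\section{Introduction}

Mean curvature flow in a Calabi-Yau manifold preserves the Lagrangian condition \cite{Smoczyk}. The programme of Thomas-Yau \cite{TY} and Joyce \cite{Joyce} proposes to use this flow, with surgeries, to break a Lagrangian into special Lagrangian pieces. Any definition of the surgeries must start from a list of the shapes that the flow can take just before a singularity.

Much is known about what \emph{may} be on this list. By Neves \cite{Neves}, the Type I blowups of a graded flow are unions of special Lagrangian cones. Joyce \cite[Principle 3.9]{Joyce} predicts that at smaller scales the flow resembles either a translating soliton, or an exact special Lagrangian that slowly collapses to its asymptotic cone. Li-Sz\'ekelyhidi \cite{LS} prove that if a singularity of an exact flow has a Type I blowup which is an integrable, multiplicity-one special Lagrangian cone with smooth link, then some finer blowup is an exact special Lagrangian current asymptotic to that cone.

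Far less is known about what \emph{is} on the list. The equivariant singularities of \cite{Neves} are modelled on Lawlor necks, by Wood \cite{Wood}. Further neck pinches of surfaces are due to Lotay-Oliveira \cite{LO} and Sz\'ekelyhidi \cite{Sz}. Madnick-Wood \cite[Thm.\ 1.3]{MW} realise every complete cohomogeneity-one special Lagrangian in the zero level set of the moment map. For the same models with $n\geq 3$, Stolarski-Su obtain precise blowup rates \cite{SS1} and examples with bounded mean curvature \cite{SS2}. In all of these works the model is described by a plane curve. The general asymptotically conical case is discussed heuristically by Ghosh \cite[\S 3.4]{Ghosh}, who announces a treatment of Lawlor necks.

In this work we solve the existence problem for arbitrary asymptotically conical special Lagrangians $N$. The difficulty that appears without symmetry can be described informally. On its ends, $N$ is the graph over a cone of a potential $\sum_w r^{2-w}p_w+\ldots$, with $0<w\leq 2$. If a flow resembles $\lambda(t)N$, then to leading order each function $\lambda(t)^w$ is a coefficient, at the vertex, of a solution to the heat equation on the cone. Such coefficients are smooth in $t$. For $\lambda=|t|^K$, this requires all the numbers $Kw$ to be integers.

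When such a $K$ exists, we build a flow by matched asymptotics. For general $N$ we instead let $\lambda$ vanish to infinite order, so that all of its powers lie in a Gevrey class, and we steer the flow from outside a ball.

\subsection*{Overview of Results}

Throughout, $N\subset\C^n$, $n\geq2$, is a connected, non-flat, immersed special Lagrangian. If $N$ is asymptotically conical, we denote its cone by $\cC$. The link of $\cC$ may be disconnected and is only required to be immersed, so multiply covered cones are allowed.

\begin{definition}\label{def-model}
A Lagrangian mean curvature flow (LMCF) $L_t$, $t\in[t_0,0)$, has a singularity at $O$ \emph{modelled on $N$ at scale $\lambda(t)$} if $\lambda(t)=o(|t|^{1/2})$ and:
\begin{itemize}
\item $(O,0)$ is the only singular space-time point, and every Type I blowup there is $\cC$.
\item The flows $s\mapsto\lambda(t)^{-1}L_{t+\lambda(t)^2s}$ converge locally smoothly to the static flow $N$ as $t\to0$.
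\item $\lambda(t)\sup_{L_t}|A|\to\max_N|A|$, and every Type II blowup is $N$, up to translation and dilation.
\end{itemize}
\end{definition}

Our first result says that exactness is the only obstruction.

\begin{theorem}[Existence of Singularities with Arbitrary Models]\label{thm-local}
Let $N$ be exact and asymptotically conical. Then there is a properly immersed, exact, almost-calibrated LMCF in the unit ball of $\C^n$ with a singularity at the origin modelled on $N$. The quantities $\lambda(t)$, $\sup_{L_t}|\theta|$ and $\sup_{L_t}|\vec H|$ tend to zero faster than any power of $|t|$.

Conversely, every Type II blowup of an exact or rational LMCF is exact.
\end{theorem}

We call $N$ \emph{commensurable} if the terms $r^{2-w}p_w$ above contain no logarithms and the exponents $w$ have rational ratios. A real number $K\geq1$ is then \emph{admissible} if every $Kw$ is an integer (Definition \ref{def-comm}). There are infinitely many admissible numbers, and each gives a flow without boundary.

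\begin{theorem}[Complete and Closed Flows]\label{thm-global}
Let $N$ be exact, asymptotically conical and commensurable, and let $K$ be admissible. Then a singularity modelled on $N$ at scale $|t|^K$ is formed by:
\begin{itemize}
\item[(a)] a complete, properly immersed, exact LMCF in $\C^n$, diffeomorphic to $N$, with $\sup|\theta|$ as small as we wish;
\item[(b)] a closed, immersed, graded LMCF in any given Calabi-Yau $n$-fold, at any given point.
\end{itemize}
If $K$ is sufficiently large, these flows have uniformly bounded mean curvature.
\end{theorem}

If $N$ and the link of $\cC$ are embedded, so are the flows of Theorems \ref{thm-local} and \ref{thm-global}(a). For $n\geq3$, Theorem \ref{thm-global} applies to every exact $N$ with planar ends, however many, and to every exact $N$ of negative rate. In the latter case all $K\in\{1,\frac32,2,\ldots\}$ are admissible, and the cohomogeneity-one examples give back the rates of \cite{SS1}.

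In dimension two no assumption on the ends is needed. We call a special Lagrangian surface \emph{algebraic} if, after hyperk\"ahler rotation, it is a finitely punctured compact Riemann surface, properly immersed by meromorphic functions.

\begin{theorem}[Classification in $\C^2$]\label{thm-surfaces}
A connected non-flat special Lagrangian $N\subset\C^2$ is a Type II blowup of a properly immersed exact LMCF in a ball if and only if it is exact and algebraic.

If such an $N$ has one end, then it models a singularity of a closed graded LMCF with bounded mean curvature in every Calabi-Yau surface. There are examples of every genus.
\end{theorem}

The Type II blowups in \cite[Thm.\ 1.2]{MW} are unique. Without symmetry, and in a ball, uniqueness can fail even modulo similarities.

\begin{theorem}[Non-Uniqueness of Type II Blowups]\label{thm-nonunique}
There is an exact, almost-calibrated LMCF in the unit ball of $\C^2$, with one singular point and a unique Type I blowup, which has a continuum of pairwise non-similar Type II blowups.
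\end{theorem}

We do not prove that commensurability is necessary in Theorem \ref{thm-global}, although the discussion above suggests that it is needed for an exactly polynomial rate. We also make no claim that these singularities are stable under perturbation.

Several ingredients have a history. Matching a collapsing minimal submanifold to a caloric function on its cone, and tuning finitely many initial parameters, goes back to Vel\'azquez \cite{Vel}. Blowup arguments for the linearised Lagrangian flow appear in \cite{STW,SS1}, and the idea of bounding $\vec H$ by way of $\theta$ is used in \cite{SS2}. Solving the heat equation sideways with Gevrey data is a method of control theory, due to Jones \cite{Jones} and Littman \cite{Littman} and developed by Martin-Rosier-Rouchon \cite{MRR}. Our alternation of two kinds of time interval is in the spirit of Lebeau-Robbiano \cite{LR}.

Section \ref{sec-prelim} studies the ends of $N$ and the heat equation on $\cC$. Section \ref{sec-approx} constructs approximate flows, and Section \ref{sec-linear} inverts their linearisations. Theorems \ref{thm-local} and \ref{thm-global} are proven in Section \ref{sec-sing}, and Theorems \ref{thm-surfaces} and \ref{thm-nonunique} in Section \ref{sec-ex}.

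\medskip
\noindent\textbf{Conventions:}
\begin{enumerate}
\item The singular time is $0$, and $\tau:=-t$. Special Lagrangians are rotated to have angle $0$.
\item A \emph{Type I blowup} is a limit, as varifolds, of parabolic rescalings about $(O,0)$.
\item A \emph{Type II blowup} is a smooth pointed limit of rescalings by $|A(p_i,t_i)|$ about points $(p_i,t_i)$ approaching a singular point, where $p_i$ maximises $|A|$ on $L_{t_i}$. This includes Hamilton's choice of points, which is the one used in \cite{MW}.
\item We use the maximum principle and the standard H\"older and Schauder estimates for parabolic equations \cite{Lieberman} without further reference.
\end{enumerate}

\section{Preliminaries}\label{sec-prelim}

\subsection{Lagrangian Graphs and Mean Curvature Flow}

On $\C^n$ let $\omega=\sum dx_j\wedge dy_j$ and $\alpha=\frac12\sum(x_jdy_j-y_jdx_j)$. A Lagrangian $L$ is \emph{exact} if $\alpha|_L$ is exact, and \emph{rational} if the periods of $\alpha|_L$ form a discrete group. A Lagrangian in a Calabi-Yau manifold is \emph{graded} if $\Omega|_L=e^{i\theta}\mathrm{vol}_L$ for a real function $\theta$, and \emph{almost-calibrated} if moreover $\operatorname{osc}\theta<\pi$. We have $\vec H=J\nabla\theta$.

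A family of Lagrangian immersions $F_t$ has \emph{velocity potential} $\cV$ if $F_t^*(\iota_{\partial_tF}\omega)=-d\cV$, that is, if its normal velocity is $J\nabla\cV$. If $\cV=\theta$, then the family is an LMCF, and $\theta$ solves the heat equation along it.

Let $F:L\to\C^n$ be a Lagrangian immersion, and let $E$ be a field of Lagrangian subspaces along $F$ transverse to $TL$. Give $T^*L$ the form $\sum dx_j\wedge d\xi_j$. By Weinstein's theorem (\cite{Weinstein}, see also \cite[\S4]{JoyceI}), near the zero section there is a unique symplectic local diffeomorphism $\Psi:T^*L\to\C^n$ which extends $F$ and maps each fibre $T^*_xL$ into $F(x)+E_x$. We call $\Psi(df)$ the \emph{graph} of the function $f$. For fixed $\Psi$, a family of graphs has velocity potential $\partial_tf$.

\subsection{Asymptotically Conical Special Lagrangians}

Let $\Sigma$ be a closed manifold immersed in $S^{2n-1}$, such that the cone $\cC=(0,\infty)\times\Sigma$ is special Lagrangian. We use coordinates $(r,\sigma)$ on $\cC$, and let $\Psi_\cC$ be the map given by the normal bundle. By uniqueness, $\Psi_\cC$ commutes with dilations. Thus dilating the graph of $f$ by $\lambda$ gives the graph of
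\[ f_\lambda(x):=\lambda^2f(x/\lambda), \]
and on the graph of $f$ the form $\alpha$ has primitive $\frac12r\partial_rf-f$.

Write $\cJ f:=(r^{-1}\nabla f,\nabla^2f)$, and use radial parallel transport to view its values in a bundle over $\Sigma$. For small $\cJ f$, the Lagrangian angle of the graph is
\begin{equation}\label{eq-angle}
\theta=\Delta f+Q(\sigma,\cJ f),
\end{equation}
where $Q$ is smooth and vanishes to second order at $\cJ f=0$. In this subsection, estimates $O(r^b)$ hold for all derivatives $(r\nabla)^i$.

We say that $N$ is \emph{asymptotically conical}, with rate $\mu<2$, if outside a compact set it equals $\Psi_\cC(\xi)$ for a closed $1$-form $\xi=O(r^{\mu-1})$ on $\{r>R\}$. Suppose that $N$ is also exact, with $\alpha|_N=d\beta$. Then $\varphi:=\frac12\xi(r\partial_r)-\beta$ satisfies $d\varphi=\xi$. We fix $w_0\in(0,1]$ such that $\varphi=O(r^{2-w_0})$, and take $R\geq1$ so large that $\cJ\varphi$ is small.

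The Lagrangian complements of a Lagrangian subspace form an affine space. So we may extend the normal spaces of $\cC$ to a field $E$ along all of $N$, and obtain a map $\Psi_N$ with $\Psi_N(\xi)=\Psi_\cC(\xi+d\varphi)$ over the ends. Let $B$ be the primitive of the closed form $\Psi_N^*\alpha+\xi\cdot dy$ on $T^*N$ which equals $\beta$ on the zero section. For a function $u(y,t)$ on $N$, the family $\lambda(t)\Psi_N(\lambda(t)^{-2}du)$ then has Liouville primitive $\lambda^2B(\lambda^{-2}du)-u$ and velocity potential
\begin{equation}\label{eq-innervel}
\cV=\partial_tu-2\lambda\lambda'\,B(\lambda^{-2}du).
\end{equation}
Over the ends, $B(\xi)=\frac12(\xi+d\varphi)(r\partial_r)-\varphi$. There (\ref{eq-innervel}) equals the derivative of $\varphi_\lambda+u$ at fixed $x=\lambda y$, as it should.

Let $\cP_b$ be the space of functions $r^bp$ on $\cC$, where $p$ is a polynomial in $\log r$ with coefficients in $C^\infty(\Sigma)$.

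\begin{lemma}[Expansion of the Ends]\label{lem-exp}
(a) The map $\Delta:\cP_b\to\cP_{b-2}$ is onto for every $b\in\R$.

(b) There are a finite set $W\subset[w_0,2]$ and a number $\delta_0\in(0,1]$ such that
\[ \varphi=\sum_{w\in W}\varphi_w+\varphi_*,\qquad 0\neq\varphi_w\in\cP_{2-w},\qquad \varphi_*=O(r^{-\delta_0}). \]
\end{lemma}
\begin{proof}
(a) With $D=r\partial_r$, we have
\[ r^{2-b}\Delta(r^bp)=\big(\Delta_\Sigma+b(b+n-2)\big)p+(2b+n-2)Dp+D^2p. \]
On the orthogonal complement of the kernel of $\Delta_\Sigma+b(b+n-2)$, this is an invertible operator plus a commuting one which lowers the degree in $\log r$. On the kernel, it is a non-zero polynomial in $D$. In both cases it is onto.

(b) Suppose that $\varphi$ is a finite sum of elements of spaces $\cP_{2-w}$ with $w\geq w_0$, plus $O(r^{2-a})$ for some $a\geq w_0$. This holds for $a=w_0$. By Taylor's theorem, $\Delta\varphi=-Q(\sigma,\cJ\varphi)$ is a finite sum of elements of spaces $\cP_{-w}$ with $w\geq2w_0$, plus $O(r^{-a-w_0/2})$.

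By (a), we can subtract finitely many terms from $\varphi$ to leave a function of size $O(r^{2-w_0})$ whose Laplacian is $O(r^{-a-w_0/2})$. By separation of variables, this function is a finite sum of harmonic elements of spaces $\cP_{2-w}$ with $w\geq w_0$, plus $O(r^{2-a-w_0/4})$. So $a$ can be increased by $w_0/4$. Repeat until $a>2$, and move the terms with $w>2$ into the remainder.
\end{proof}

\begin{definition}\label{def-comm}
$N$ is \emph{commensurable} if, for some choice of the primitive $\beta$, each $\varphi_w$ is homogeneous and the elements of $W$ have rational ratios. A real number $K\geq1$ is \emph{admissible} if $KW\subset\Z$.
\end{definition}

\subsection{The Heat Equation on a Cone}

The next lemma solves the heat equation outwards from the vertex. The solution vanishes at the vertex to a prescribed order, and it depends locally on time.

\begin{lemma}[Sideways Inverse]\label{lem-side}
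Let $b>b'>0$. There is a linear operator $G$ with the following property. Let $h\in(0,1]$, and let $g$ be a smooth function on $(\cC\cap\{r\leq4\})\times I$, for an interval $I$, such that
\[ |(r\nabla)^i\partial_t^jg|\leq A_i(t)\,r^{b-2}h^{-j}(j!)^{3/2}\qquad\text{for all }i,j\geq0, \]
where $A_0\leq A_1\leq\ldots$ are locally bounded. Then $(\partial_t-\Delta)Gg=g$, and
\[ |(r\nabla)^i\partial_t^jGg|\leq e^{C_i/h^2}A_{i'}(t)\,r^{b'}(h/6)^{-j}(j!)^{3/2}. \]
Here $C_i$ and $i'$ depend only on $i,b,b'$ and $\Sigma$. If $g$ vanishes on a time interval, then so does $Gg$.
\end{lemma}
\begin{proof}
Consider first the multiples of one eigenfunction of $-\Delta_\Sigma$, with eigenvalue $\gamma(\gamma+n-2)$, $\gamma\geq0$. On these, $r^2\Delta=(D+\gamma+n-2)(D-\gamma)$. Put $|g|_a:=\sup(r/4)^{-a}|g|$.

Given $a>a'>0$, let $\bar a=\frac12(a+a')$ and define a right inverse $T$ of $\Delta$ as follows. Invert $D+\gamma+n-2$ by integrating from $r=0$. Then invert $D-\gamma$ by integrating from $r=0$ if $\gamma\leq\bar a$, and from $r=4$ otherwise. Direct integration gives
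\[ |Tg|_{a'}\leq\frac{16\,|g|_{a-2}}{a\,\big(|\gamma-\bar a|+\frac12(a-a')\big)}. \]
Let $T_0$ be this operator for $(a,a')=(b,b')$. For $l\geq1$, let $T_l$ be this operator for $(b'+l+1,b'+l)$. The values of $\bar a$ for $T_1,\ldots,T_l$ have spacing one, so the $m$-th smallest of the numbers $|\gamma-\bar a|+\frac12$ is at least $m/2$. Hence, uniformly in $\gamma$,
\[ |T_l\cdots T_0g|_{b'}\leq|T_l\cdots T_0g|_{b'+l}\leq C\,32^l\,(l!)^{-2}\,|g|_{b-2}. \]

Now set
\[ Gg:=-\sum_{l\geq0}T_l\cdots T_0\,\partial_t^lg. \]
We have $((l+j)!)^{3/2}\leq3^{l+j}(l!\,j!)^{3/2}$ and $\sum_l(96/h)^l(l!)^{-1/2}\leq e^{C/h^2}$. So the series converges, and satisfies the claimed bound for $i=0$ with $h/3$ in place of $h/6$. Applying $\partial_t-\Delta$ gives a telescoping sum equal to $g$.

For general $g$ we sum over the eigenfunctions. The Fourier coefficients of $g$ decay faster than any power of $\gamma$, while the number and the $C^i$ norms of the eigenfunctions grow polynomially. This gives the bounds for all derivatives along $\Sigma$. Radial derivatives are then bounded using the equation and interpolation. This costs at most $i$ further time derivatives, which are absorbed by passing from $h/3$ to $h/6$.
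\end{proof}

The space $L^2(\cC,e^{-r^2/4})$ has an orthonormal basis $\{e_i\}$ of functions of the form
\[ r^\gamma\psi(\sigma)L_m^{(\gamma+n/2-1)}(r^2/4), \]
where $\psi$ is an eigenfunction as above and $L_m$ is a Laguerre polynomial. They satisfy $(\Delta-\frac12r\partial_r)e_i=-\frac12d_ie_i$, where the \emph{degrees} $d_i=\gamma+2m$ tend to infinity. Define
\begin{equation}\label{eq-moment}
\rho:=(\tau+r^2)^{1/2},\qquad c_i[u](t):=\tau^{-n/2}\int_\cC u(x,t)\,e_i(x/\sqrt\tau)\,e^{-r^2/4\tau}.
\end{equation}

\begin{lemma}\label{lem-moments}
Suppose that $u$ solves the heat equation on $\cC$ on an interval of negative times, and $|u|\leq\rho^P$ for some $P>0$. Then $c_i[u]$ is a constant multiple of $\tau^{d_i/2}$.
\end{lemma}
\begin{proof}
The function $\tau^{-(n+d_i)/2}e_i(x/\sqrt\tau)e^{-r^2/4\tau}$ solves the backwards heat equation, so we need only justify integration by parts at the vertex. Use cutoffs $\chi_a$ which are a fixed function of $\log r/\log a$. Since $n\geq2$, the integrals of $|\Delta\chi_a|$ and $|\nabla\chi_a|(1+|\nabla e_i|)$ tend to zero as $a\to0$. As $u$ is bounded near the vertex, this suffices.
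\end{proof}

\section{Approximate Solutions}\label{sec-approx}

In this section we correct the family $\lambda(t)N$ so that it solves the flow up to an error of size $\lambda^{2+c}r^{-2}$ near the singularity, for some $c>0$. This is the accuracy required, since a perturbation of the potential by $o(\lambda^2)$ does not change the Type II blowup. We treat Theorems \ref{thm-local} and \ref{thm-global} together, as the \emph{local case} and the \emph{global case}. The initial time $t_0<0$ is always close to $0$, and constants in \S\ref{sec-approx} and \S\ref{sec-linear} are independent of it.

\subsection{The Setup}

\textbf{The local case.} Fix a non-decreasing function $\zeta$, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$, with $|\zeta^{(j)}|\leq C^{j+1}(j!)^{3/2}$. Let $\kappa\in(0,1)$ be a constant, to be chosen in \S\ref{sec-spaces}. For $k\geq1$ put
\[ t_k:=-\sum_{j\geq k}2j^{-2},\qquad t_k':=t_k+k^{-2},\qquad I_k:=[t_k,t_{k+1}],\qquad\lambda_k:=e^{-(1+\kappa)^k}. \]
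Define $\lambda=e^{-\ell}$, where
\[ \ell(t):=(1+\kappa)^k\big(1+\kappa\,\zeta(k^2(t-t_k))\big)\qquad\text{for }t\in I_k. \]
So $\lambda$ falls from $\lambda_k$ to $\lambda_{k+1}=\lambda_k^{1+\kappa}$ during $[t_k,t_k']$, and is constant during the \emph{pause} $[t_k',t_{k+1}]$. We take $t_0:=t_{k_0}$ with $k_0$ large, and set
\[ \Lambda:=\lambda,\qquad 1/K:=0,\qquad r_0:=4,\qquad L^\circ:=\cC\cap\{r\leq4\}. \]

\noindent\textbf{The global case.} Here we set
\[ \lambda:=\tau^K,\qquad\Lambda:=\rho^{2K}. \]
For Theorem \ref{thm-global}(a), let $L^\circ:=\cC$. For (b), we close up the cone. If $\gamma$ is an immersed curve in $\C\setminus\{0\}$, then $\gamma\cdot\Sigma$ is an immersed Lagrangian with angle $\arg\gamma'+(n-1)\arg\gamma$. Let $\gamma$ leave $0$ along the positive real axis, turn, and end by running inwards along a ray. Cap this end with a small rotated copy of $N$, made exactly conical outside a compact set by cutting off $\varphi$. The angle changes by the same amount along each component of $\gamma\cdot\Sigma$, so the result $L^\circ$ is graded. After a small Hamiltonian perturbation, the cap misses the origin.

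We scale this $L^\circ$ into a small Darboux ball about the given point $O$, in which the Calabi-Yau structure is standard at $O$. It is still graded, and $\theta\to0$ at the vertex on every component of $\cC$.

In both (a) and (b), fix a small $r_0$ such that $L^\circ$ contains $\cC\cap\{r\leq2r_0\}$. Outside $\{r\leq r_0\}$, redefine $r$ to be a smooth function on $L^\circ$ with values in $(r_0,2r_0]$ which is constant outside $\cC\cap\{r\leq2r_0\}$.

\medskip
\noindent\textbf{Both cases.} Let $\Psi$ be the Weinstein map of $L^\circ$ given by the Euclidean normal bundle. Over $\{r\leq r_0\}$, the ambient Lagrangian angle of the graph of $f$ is
\[ \theta=\Delta f+\Theta(r,\sigma,\cJ f), \]
where $\Theta$ is smooth up to $r=0$ and $\Theta(0,\cdot,\cdot)=Q$. In flat space $\Theta=Q$.

Extend $r$ from the ends of $N$ to a positive smooth function on $N$ which is at most $R$ off the ends. On $\lambda N$ we use its multiple by $\lambda$, again called $r$. The space-time $\cM$ is obtained by gluing the \emph{inner chart} $\{r<2R\lambda\}\subset N\times[t_0,0)$ to the \emph{outer chart} $\{r>R\lambda\}\subset L^\circ\times[t_0,0)$, by $x=\lambda(t)y$. On the overlap, the two meanings of $r^2\partial_t$ differ by $O(\lambda|\lambda'|)\,r\partial_r$, which is negligible. The function
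\[ \eps:=\Lambda/r \]
is bounded on $\cM$.

We write $g_1\lesssim g_2$ if $g_1\leq C_\eta\Lambda^{-\eta}g_2$ for every $\eta>0$. We write $g_1=O_*(g_2)$ if
\[ |(r\nabla)^i(r^2\partial_t)^jg_1|\lesssim g_2\qquad\text{for all }i\geq0\text{ and }j\in\{0,1\}. \]
For instance $|\log r|\lesssim1$. In the local case, $\ell$, $|\ell'|$, $|\ell''|$ and $e^{Ck^6}$ are all $\lesssim1$ on $I_k$.

Let $\varphi_{w,\lambda}$ and $\varphi_{*,\lambda}$ be the rescalings of $\varphi_w$ and $\varphi_*$. On $\{R\lambda<r\leq r_0\}$,
\begin{equation}\label{eq-phibounds}
\cJ\varphi_{w,\lambda}=O_*(\eps^w),\qquad\cJ\varphi_{*,\lambda}=O_*(\eps^{2+\delta_0}),\qquad|\partial_t\varphi_\lambda|\lesssim\Lambda^{-1/K}r^2\eps^{w_0}.
\end{equation}
In the global case this uses $Kw\geq1$, and holds without the loss $\Lambda^{-\eta}$.

\subsection{The Outer Corrections}

We look for a potential $\varphi_\lambda+V$. Since $\lambda N$ is special Lagrangian, its error $\cV-\theta$ is
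\begin{equation}\label{eq-err}
\partial_t\varphi_\lambda+(\partial_t-\Delta)V-\cR(r,\sigma,\cJ\varphi_\lambda,\cJ V),
\end{equation}
where
\[ \cR(r,\sigma,a,b):=\Theta(r,\sigma,a+b)-\Theta(0,\sigma,a)=r\cR'+b\cdot\cR''. \]
The functions $\cR'$ and $\cR''$ are smooth, and $\cR''$ vanishes at $(r,a,b)=0$. In the local case $\cR'=0$.

In the global case put $\nu:=1/(2K-1)$, and note that $r\leq\eps^\nu$. Let $\overline W$ be the finite set of numbers in $(0,2]$ which are sums of elements of $W$ in the local case, or of $W\cup\{\nu\}$ in the global case. We will take $V=\sum_{w\in\overline W}V_w$.

Give \emph{weight} $w$ to $\cJ\varphi_{w,\lambda}$ and $\cJ V_w$, weight $2+\delta_0$ to $\cJ\varphi_{*,\lambda}$, and weight $\nu$ to $r$. Let $\cR_w$ be the sum of the monomials of total weight $w$ in the Taylor series of $\cR$. Each monomial contains a factor $r$ or $\cJ V_{w'}$, and only indices $w'<w$ occur. We may therefore try to solve
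\begin{equation}\label{eq-hier}
(\partial_t-\Delta)V_w=-\partial_t\varphi_{w,\lambda}+\cR_w,\qquad w\in\overline W,
\end{equation}
in increasing order of $w$. Here $\varphi_w:=0$ for $w\notin W$.

\begin{proposition}[Outer Corrections]\label{prop-outer}
The equations (\ref{eq-hier}) have smooth solutions on $\cC\cap\{r\leq r_0\}$ such that, for $r>R\lambda$,
\[ r^{-2}V_w,\ \partial_tV_w=O_*\big(\min(\eps^w,r)\big),\qquad|\partial_tV_w|\lesssim\Lambda^{-1/K}r^2\eps^{w_0}. \]
In the local case, each $V_w$ vanishes during the pauses.
\end{proposition}
\begin{proof}
\emph{The local case.} Let $\cG(w,b)$ be the class of tensors $g$ for which there is a constant $C'$ such that
\[ |(r\nabla)^i\partial_t^jg|\leq C_{i,\eta}\,\lambda(t)^{w-\eta}\,r^b\,(C'k^3)^j(j!)^{3/2}\qquad\text{on }I_k, \]
for all $i,j,k$ and $\eta>0$. These classes are preserved by $\partial_t$, and the indices $(w,b)$ add under products. By Lemma \ref{lem-side}, $\partial_t-\Delta$ has a right inverse $\cG(w,b-2)\to\cG(w,b')$ whenever $b>b'>0$.

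At a fixed time in $I_k$, the seminorm $\|g\|:=\sum_j|g^{(j)}|k^{-3j}(j!)^{-3/2}$ is submultiplicative. The terms with $j\geq1$ in $\|\ell\|$ sum to at most $C\ell/k$. Hence $\|e^{-w\ell}\|\leq\lambda^{w-Cw/k}$, and so $\lambda^w\in\cG(w,0)$. Also $\ell\in\cG(0,0)$. It follows that $\varphi_{w,\lambda}\in\cG(w,b)$ for every $b<2-w$.

Choose numbers $a_w\in(1,2)$, strictly decreasing in $w\in\overline W$. Suppose that $V_{w'}\in\cG(w',2-w'+a_{w'})$ for all $w'<w$. Then the right side of (\ref{eq-hier}) lies in $\cG(w,a-w)$ for some $a>a_w$, and we obtain $V_w\in\cG(w,2-w+a_w)$. Thus $V_w$ and each of its time derivatives are $O_*(r^3\eps^w)$, which implies the estimates. By the same induction, the right side of (\ref{eq-hier}) vanishes during the pauses, and hence so does $V_w$.

\emph{The global case.} For an integer $m\geq0$ and a real $j\geq0$, say that the elements of $\tau^m\cP_{j-m/K}$ have \emph{type} $(m,j)$ and weight $m/K+\nu j$, and likewise for tensors. Since $K$ is admissible, $r^{-2}\varphi_{w,\lambda}$ and $\cJ\varphi_{w,\lambda}$ have type $(Kw,0)$. The function $r$ has type $(0,1)$. So these weights agree with the earlier ones.

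Types add under products. The operator $r^2\partial_t$ kills type $(0,j)$, and takes type $(m,j)$ to type $(m-1,j+2-1/K)$, which has the same weight. Note that $2-1/K\geq1$.

By induction, the right side $g$ of (\ref{eq-hier}) is a finite sum of terms of weight $w$ with $j\geq1$. With $\Delta^{-1}$ given by Lemma \ref{lem-exp}(a), the series
\[ V_w:=-\sum_{l\geq0}\Delta^{-1}(\partial_t\Delta^{-1})^lg \]
terminates and solves (\ref{eq-hier}). Moreover $r^{-2}V_w$ is again a finite sum of terms of weight $w$ with $j\geq1$, which closes the induction. For $r>R\lambda$, such terms satisfy
\[ \tau^mr^{j-m/K}=(\lambda/r)^{m/K}r^j\leq Cr,\qquad\tau^mr^{j-m/K}\leq\rho^{2m}r^{j-m/K}=\eps^{m/K}r^j\leq\eps^w. \]
This proves the first estimate, and also that $|\partial_tV_w|\lesssim\rho^{-2}r^2\eps^w$. Finally, $\rho^{-2}=\Lambda^{-1/K}$, and $V_w$ is independent of $t$ when $w<w_0$.
\end{proof}

\subsection{The Error Estimate}

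Fix a cutoff $\chi$, equal to $0$ on $(-\infty,2R]$ and to $1$ on $[3R,\infty)$, and let $\chi_\lambda:=\chi(r/\lambda)$. In the global case, fix also a cutoff $\psi_0$, supported in $\{r<r_0\}$ and equal to $1$ on $\{r\leq r_0/2\}$. On the outer chart define
\[ f:=\varphi_\lambda+\chi_\lambda V\quad\text{(local case)},\qquad f:=\psi_0\,(\varphi_\lambda+\chi_\lambda V)+Z\quad\text{(global case)}, \]
where $Z$ is chosen below. Since $\min(\eps^w,r)\leq\Lambda^{w/(1+w)}$, the tensor $\cJ(\chi_\lambda V)$ is bounded by a positive power of $\Lambda$. So the graph of $f$ is defined, provided that $t_0$, and in the global case $r_0$, are small.

For a function $u$ on $\cM$ with $\cJ u$ small, let $L_t[u]$ be the Lagrangian given by $\lambda\Psi_N(\lambda^{-2}du)$ on the inner chart and by $\Psi(d(f+u))$ on the outer chart. The two descriptions agree on the overlap, and so do the velocity potentials (\ref{eq-innervel}) and $\partial_t(f+u)$. Put
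\[ \cE(u):=\cV-\theta,\qquad E:=\cE(0). \]
Then $L_t[u]$ is an LMCF wherever $\cE(u)=0$.

\begin{proposition}[Error Estimate]\label{prop-error}
There is $c>0$, independent of $\kappa$, such that
\[ E=O_*(\Lambda^{2+c}r^{-2}). \]
In the global case this holds for a choice of $Z$ with $Z,\ r^2\partial_tZ=O_*(\Lambda^{2+c})$, for which also $E\to0$ as $t\to0$ at each point of $L^\circ$.
\end{proposition}
\begin{proof}
First take $Z=0$. Choose $c\in(0,\delta_0/2]$ so that every sum of weights which exceeds $2$ is at least $2+3c$.

On $\{r\leq3R\lambda\}$, the quantities $r$, $\Lambda$ and $\lambda$ are comparable. Each of $\lambda\lambda'$, $r^{-2}V$, $\partial_tV$ and the deviation of the ambient structure from the flat one is $O_*(\lambda)$. So $E=O_*(\lambda)$, which suffices. In the global case, on $\{r\geq r_0/2\}$, the claim is only that $E$ has bounded derivatives. This holds because $V$ and $\varphi_{w,\lambda}$ are polynomial in $t$, and $K(2+\delta_0)>2$.

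Elsewhere, (\ref{eq-err}) and (\ref{eq-hier}) give
\[ E=\partial_t\varphi_{*,\lambda}-\Big(\cR-\sum_{w\in\overline W}\cR_w\Big). \]
The first term is $O_*(\Lambda^{2+\delta_0-1/K}r^{-\delta_0})$. This is $O_*(\Lambda^{2+\delta_0/2}r^{-2})$, where in the global case we use $r\leq\rho$ and $K\geq1$.

For the second term, apply Taylor's theorem to $\cR'$ and $\cR''$ to high order. The term becomes a finite sum of monomials of weight at least $2+3c$, with coefficients $O_*(1)$. A factor of weight $w$ is $O_*(\eps^w)$. Each monomial contains a factor $r$ or $\cJ V_w$. This factor has some weight $w\leq2$ and is also $O_*(r)$, so it is $O_*(\eps^{(1-c)w}r^c)$. As $\eps$ is bounded, the monomial is
\[ O_*(\eps^{2+c}r^c)=O_*(\Lambda^{2+c}r^{-2}). \]

In the global case, the estimate shows that $E$ has a smooth limit $E_0$ on $L^\circ$ as $t\to0$, satisfying the same bounds with $\rho=r$. Put
\[ Z:=\tau E_0\,\chi(r/\sqrt\tau). \]
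On its support, $r$ and $\rho$ are comparable, so $Z$ obeys the stated bounds. Adding $Z$ therefore preserves the estimate for $E$. Since $Z=0$ and $\partial_tZ=-E_0$ at $t=0$, the new error vanishes there.
\end{proof}

\section{The Linearised Flow}\label{sec-linear}

Write $\cE(u)=E+\cL u+\cQ(u)$, where $\cL$ is the linearisation at $u=0$. In this section we construct a right inverse of $\cL$ whose values are $o(\lambda^2)$ near the singularity. A general solution of the Cauchy problem does not decay in this way. In the local case we force decay by a control supported in $\{r\geq3\}$. In the global case we adjust finitely many parameters in the initial data.

\subsection{Function Spaces and a Barrier}\label{sec-spaces}

Fix $\delta\in(0,\min(c/4,w_0/10))$. In the local case, set $\kappa:=\delta/10$. In the global case, choose $\delta$ so that
\[ P:=2K(2+2\delta) \]
is not one of the degrees $d_i$.

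Let $s:=\min(r,1/\ell)$ in the local case, and $s:=r$ in the global case. Then $\Lambda\leq Cs$ and $s\leq r\lesssim s$. At each point of $\cM$, take a backwards parabolic cylinder whose radius is a small fixed multiple of $s$. On it, $r$, $s$ and $\Lambda$ vary by bounded factors. In the local case this is because $\ell^{-2}\ell'\to0$.

Let $|\cdot|_{i,1/2}$ denote the parabolic $C^{i,1/2}$ norm on the cylinder, intersected with the domain and rescaled to unit size. Define Banach spaces $\cX$ and $\cY$ by the norms
\[ \|u\|_\cX:=\sup\Lambda^{-2-2\delta}|u|_{2,1/2},\qquad\|g\|_\cY:=\sup\Lambda^{-2-3\delta}s^2|g|_{0,1/2}. \]
Their elements are functions on $\cM$ in the global case, and on $\cM\cap\{r\leq2\}$ in the local case.

The expression $\cE(u)-\partial_tu$ is a smooth function of $\cJ u$ and the space-time point. By (\ref{eq-phibounds}) and Proposition \ref{prop-outer}, together with $s^2\ell'\to0$ in the local case, this function and its derivatives in $\cJ u$ are uniformly Lipschitz on the rescaled cylinders, up to the term $E$. Hence $\cL$ is uniformly parabolic on these cylinders, with uniformly H\"older coefficients and no term of order zero.

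\begin{lemma}\label{lem-nonlin}
We have $\|E\|_\cY\to0$ as $t_0\to0$. For $u,v$ in a fixed small ball of $\cX$,
\[ \|\cQ(u)-\cQ(v)\|_\cY\leq C(\|u\|_\cX+\|v\|_\cX)\|u-v\|_\cX. \]
\end{lemma}
\begin{proof}
Since $3\delta<c$, Proposition \ref{prop-error} shows that the region where $\Lambda$ is small contributes little to $\|E\|_\cY$. In the local case this region is everything. In the global case, $r$ is bounded below on the remaining region. There $E$ and its spatial derivatives are Lipschitz in $t$ and vanish at $t=0$, so their contribution also tends to zero.

For the second claim, $|\cJ u|_{0,1/2}\leq Cs^{-2}\Lambda^{2+2\delta}\|u\|_\cX\leq C\|u\|_\cX$. The function $\cQ$ vanishes to second order in $\cJ u$, and $s^{-2}\Lambda^{4+4\delta}\leq C\Lambda^{2+3\delta}$.
\end{proof}

On $\{r\leq r_0\}$, let $q$ be the function $|\mathbf x|^2+\lambda^2$ of $\lambda N$, where $\mathbf x$ is the position vector. It is comparable to $r^2$.

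\begin{lemma}[Barrier]\label{lem-barrier}
Let $\eta\in(0,1)$. For $t$ close to $0$, we have $\cL q^\eta\leq-\eta^2q^{\eta-1}$. This holds on all of $\cM$ in the local case, and on $\{r\leq\sqrt\tau\}$ in the global case.
\end{lemma}
\begin{proof}
Since $\lambda N$ is minimal, $\Delta_{\lambda N}q=2n$ and $|\nabla q|^2\leq4q$. Hence
\[ \Delta_{\lambda N}q^\eta\geq\eta(2n-4+4\eta)q^{\eta-1}\geq4\eta^2q^{\eta-1}. \]
The linearisation of $\theta$ at a special Lagrangian is its Laplacian. So in the stated regions
\[ \cL=\partial_t-\Delta_{\lambda N}+o(1)\cdot\cJ\qquad\text{as }t\to0. \]
We have $|\cJ q^\eta|\leq Cq^{\eta-1}$. Finally, $|\partial_tq|\leq C|\lambda'/\lambda|\,\lambda^{w_0}r^{2-w_0}$, which tends to zero uniformly in these regions.
\end{proof}

\subsection{The Local Case}

In this subsection, solutions of linear equations vanish on the boundary $\{r=4\}$. Comparison with a multiple of $C-q^\eta$ shows that, on any interval $[t',t'']\subset I_k$,
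\begin{equation}\label{eq-forward}
\sup|u|\lesssim\sup|u(\cdot,t')|+\sup r^2|\cL u|.
\end{equation}
The next lemma uses a pause to reduce a solution by a definite power of $\lambda$.

\begin{lemma}[Damping Lemma]\label{lem-damp}
For $k$ large there is a linear map from continuous data $u_0$ at time $t_k'$ to smooth functions $g_k$, supported in $\{r\geq3\}\times(t_k',t_{k+1})$, such that the solution of $\cL u=g_k$ with initial data $u_0$ satisfies
\[ \sup|g_k|\lesssim\sup|u_0|,\qquad\sup|u(\cdot,t_{k+1})|\lesssim\lambda_k^{w_0}\sup|u_0|. \]
\end{lemma}
\begin{proof}
Normalise $\sup|u_0|=1$. During the pause, $\lambda$ is constant and $V=0$, so $\cL=\partial_t-\Delta_{\lambda N}$. Let $U$ solve $\cL U=0$ with initial data $u_0$.

The domain $\lambda N\cap\{r\leq4\}$ has uniformly bounded volume. By the Michael-Simon inequality \cite{MS} and Nash's argument, its Dirichlet heat semigroup at time $a$ maps $L^2$ to $L^\infty$ with norm at most $C(n)a^{-n/4}$. Together with the spectral theorem, this gives
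\[ |\partial_t^jU|\leq Ck^{n/2}(Ck^2)^jj!\qquad\text{for }t-t_k'\geq\tfrac16k^{-2}. \]
Each $\partial_t^jU$ solves the heat equation. Local estimates at scale $\min(r,1/k)$ therefore give the same bound for $(r\nabla)^i\partial_t^jU$ when $t-t_k'\geq\frac13k^{-2}$, with an extra factor $C_ik^i$.

Put $\zeta_k(t):=\zeta(k^2(t-t_k'))$. Let $v:=G(\chi_\lambda\zeta_k'U)$, using Lemma \ref{lem-side} with $b=2$, $b'=1$ and $h=(Ck^2)^{-1}$. Then $|(r\nabla)^iv|\lesssim r$, and $v$ vanishes near both ends of the pause.

Let $\psi$ be a cutoff equal to $1$ for $r\leq3$ and to $0$ for $r\geq\frac72$. The function
\[ \hat u:=(1-\zeta_k)U+\psi\chi_\lambda v \]
equals $u_0$ at time $t_k'$ and vanishes at time $t_{k+1}$. It solves $\cL\hat u=g_k+e$, where
\[ g_k:=[\cL,\psi]v-(1-\psi)\zeta_k'U,\qquad e:=\psi\big(\cL(\chi_\lambda v)-\zeta_k'U\big). \]
This defines $g_k$, which has the required support and size. Furthermore,
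\[ \cL(\chi_\lambda v)-\zeta_k'U=(\chi_\lambda^2-1)\zeta_k'U-[\Delta_\cC,\chi_\lambda]v+(\Delta_\cC-\Delta_{\lambda N})(\chi_\lambda v). \]
The first two terms are supported in $\{r\leq3R\lambda\}$. Hence
\[ r^2|e|\lesssim\lambda^2+\lambda+(\lambda/r)^{w_0}r\leq C\lambda^{w_0}. \]
Now apply (\ref{eq-forward}) to $u-\hat u$.
\end{proof}

\begin{proposition}\label{prop-invlocal}
In the local case there is a linear map $\cS:\cY\to\cX$, bounded independently of $t_0$, with $\cL\cS g=g$ on $\{r\leq\frac32\}$.
\end{proposition}
\begin{proof}
Let $\|g\|_\cY\leq1$, and let $\tilde g$ be $g$ times a fixed cutoff, supported in $\{r<2\}$ and equal to $1$ on $\{r\leq\frac32\}$. Starting from $u(\cdot,t_0)=0$, solve $\cL u=\tilde g+g_k$ on each $I_k$ in turn. Here $g_k$ is the function that Lemma \ref{lem-damp} assigns to $u(\cdot,t_k')$. The solution depends linearly on $g$.

Put $m_k:=\sup|u(\cdot,t_k)|$. On $I_k$ we have $r^2|\tilde g|\lesssim\lambda_k^{2+3\delta}$. So (\ref{eq-forward}) and Lemma \ref{lem-damp} give
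\[ \sup_{I_k}|u|\lesssim m_k+\lambda_k^{2+3\delta},\qquad m_{k+1}\lesssim\lambda_k^{w_0}m_k+\lambda_k^{2+3\delta}. \]
Since $(1+\kappa)(2+\frac52\delta)<2+3\delta$, induction shows that $m_k\leq\lambda_k^{2+5\delta/2}$ for all $k\geq k_0$, provided that $k_0$ is large. Since $(1+\kappa)(2+2\delta)<2+\frac52\delta$, it follows that $|u|\leq C\lambda(t)^{2+2\delta}$.

The functions $g_k$ vanish on $\{r<3\}$. Schauder estimates therefore bound the $\cX$-norm of $\cS g:=u|_{\{r\leq2\}}$.
\end{proof}

\subsection{The Global Case}

\begin{proposition}\label{prop-invglobal}
In the global case there is a linear map $\cS:\cY\to\cX$, bounded independently of $t_0$, with $\cL\cS g=g$.
\end{proposition}
\begin{proof}
Fix a non-zero bump function $\chi_0(r)\geq0$ supported in $(1,2)$, and write $\tau_0=-t_0$. We use initial data of the form
\begin{equation}\label{eq-init}
u(x,t_0)=\tau_0^{P/2}\sum_{d_i<P}a_i\,(\chi_0e_i)(x/\sqrt{\tau_0}).
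\end{equation}
The $e_i$ are analytic in $r$, hence linearly independent on every annulus. So the matrix $\int\chi_0e_ie_je^{-r^2/4}$, where $d_i,d_j<P$, is positive definite.

Let $T\in[t_0/2,0]$, and put $\|u\|:=\sup\rho^{-P}|u|$. Call a solution of $\cL u=g$ up to time $T$ \emph{balanced} if it satisfies (\ref{eq-init}), if $\|u\|<\infty$, and, when $T<0$, if
\[ c_i[u](T)=0\qquad\text{for all }d_i<P. \]
Here the integral (\ref{eq-moment}) is taken over $\{R\lambda<r<r_0\}$. We claim that, for $t_0$ close to $0$, balanced solutions satisfy
\begin{equation}\label{eq-apriori}
\|u\|\leq C\|g\|_\cY,
\end{equation}
with $C$ independent of $t_0$ and $T$.

\emph{Step 1: Reduction to the parabolic region.} Let $\eta=\delta/2$, and consider $b_1:=\tau^{P/2}(1-(q/\tau)^\eta)$ on $\{r\leq\sqrt\tau/M\}$. If $M$ is large and $t_0$ is close to $0$, then $q/\tau$ is small. So $b_1\geq\frac12\tau^{P/2}$, and Lemma \ref{lem-barrier} gives
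\[ \cL b_1\geq\tau^{P/2-1}\big(\eta^2(q/\tau)^{\eta-1}-C\big)\geq\tfrac12\eta^2\tau^{P/2}(q/\tau)^\eta q^{-1}\geq C^{-1}\Lambda^{2+3\delta}r^{-2}. \]
In the last step we used $q/\tau\geq\lambda^2$.

Next consider $b_2:=r^P-M'\tau r^{P-2}$ on $\{r\geq M\sqrt\tau\}$. We have
\[ \cL b_2\geq(M'-C-CM'M^{-2})\,r^{P-2}. \]
Taking $M'$ and then $M$ large gives $\cL b_2\geq r^{P-2}$ and $b_2\geq\frac12r^P$.

The data (\ref{eq-init}) vanish in both regions. The maximum principle therefore gives
\begin{equation}\label{eq-middle}
\|u\|\leq C\|g\|_\cY+C\sup\{\rho^{-P}|u|\ :\ M^{-1}\leq r/\sqrt\tau\leq M\}.
\end{equation}

\emph{Step 2: Proof of (\ref{eq-apriori}).} If it fails, there is a sequence of balanced solutions with $t_0\to0$, $\|u\|=1$ and $\|g\|_\cY\to0$. Their coefficients $a_i$ are bounded. By (\ref{eq-middle}), $\rho^{-P}|u|$ is bounded below at some point with $M^{-1}\leq r/\sqrt\tau\leq M$. Rescale parabolically so that this point has $\tau=1$, and multiply $u$ by a constant to keep $\|u\|=1$.

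The rescaled operators converge to $\partial_t-\Delta_\cC$ on compact subsets of $\cC\times(-\infty,0)$. By H\"older estimates, a subsequence converges to a non-zero solution $u_\infty$ of the heat equation on $\cC$, with $|u_\infty|\leq\rho^P$. It is defined for $\tau$ between two values $0\leq\tau_-<\tau_+\leq\infty$. The convergence is locally uniform up to any endpoint which is finite and positive. By Lemma \ref{lem-moments},
\[ c_i[u_\infty]=\bar c_i\,\tau^{d_i/2},\qquad\text{while}\qquad|c_i[u_\infty]|\leq C_i\tau^{P/2}. \]

Let $d_i<P$. If $\tau_-=0$, then letting $\tau\to0$ gives $\bar c_i=0$. If $\tau_->0$, then $\bar c_i=0$ by the balancing condition and dominated convergence.

Now if $\tau_+=\infty$, letting $\tau\to\infty$ gives $\bar c_i=0$ for $d_i>P$ as well. If $\tau_+<\infty$, then the initial data of $u_\infty$ have the form (\ref{eq-init}), and have $c_i=0$ for $d_i<P$. By positive definiteness these data vanish, so again every $\bar c_i$ is zero. In both cases $u_\infty=0$, a contradiction.

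\emph{Step 3: Existence.} Fix $T<0$ and $g\in\cY$. The Cauchy problem with data (\ref{eq-init}) has a unique bounded solution. The map $(a_i)\mapsto(c_i[u](T))$ is an affine map between spaces of the same dimension. Its linear part is injective, by (\ref{eq-apriori}) with $g=0$. So a balanced solution exists.

Letting $T\to0$ along a subsequence gives a balanced solution with $T=0$. By (\ref{eq-apriori}) it is unique, and so depends linearly on $g$. Call it $\cS g$. Since $\rho^P=\Lambda^{2+2\delta}$ and $|a_i|\leq C\|u\|$, Schauder estimates give $\|\cS g\|_\cX\leq C\|g\|_\cY$.
\end{proof}

\section{Analysis of Singularities}\label{sec-sing}

We now perturb the approximate solutions to true flows, and identify their blowups. This proves Theorems \ref{thm-local} and \ref{thm-global}.

\subsection{Existence of the Flows}

By Lemma \ref{lem-nonlin} and Propositions \ref{prop-invlocal} and \ref{prop-invglobal}, the map
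\[ u\longmapsto-\cS\big(E+\cQ(u)\big) \]
is a contraction of a small ball in $\cX$ when $t_0$ is close to $0$. Its fixed point satisfies $\|u\|_\cX\leq C\|E\|_\cY$. It solves $\cE(u)=0$ everywhere in the global case, and on $\{r\leq\frac32\}$ in the local case. By parabolic regularity, it is smooth in the interior of this region for $t>t_0$. We discard an initial time interval.

In the global case, put $L_t:=L_t[u]$. In the local case, let $L_t$ be the part of $L_t[u]$ in the unit ball. As $|\mathbf x|\geq r$ on a normal graph over $\cC$, this part lies in $\{r<1\}$ and is properly immersed.

In the local case and in Theorem \ref{thm-global}(a), the Liouville primitives $\lambda^2B(\lambda^{-2}du)-u$ and $(\frac12r\partial_r-1)(f+u)$ agree on the overlap of the charts. So $L_t$ is exact. In (a), at each point $L_t$ is $C^1$-close at scale $r$ to $\lambda N$ or to $\cC$. It is as close as we wish if first $r_0$ and then $|t_0|$ are small, which makes $\sup|\theta|$ as small as we wish. The same closeness holds in the local case. In both, it shows that $L_t$ is embedded if $N$ and $\Sigma$ are. In (b), $L_t$ is closed and graded by construction.

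\subsection{The Type I and Type II Blowups}

\begin{proposition}\label{prop-blowups}
The flow $L_t$ has a singularity at $O$ modelled on $N$ at scale $\lambda(t)$.
\end{proposition}
\begin{proof}
On each rescaled cylinder, the flow is a graph with bounded $C^{1,1/2}$ norm. Interior estimates for mean curvature flow then bound all higher derivatives. In particular $|A|\leq C/s$. Away from $O$, the flow is a graph with small gradient on cylinders of fixed size, so the same estimates show that no point other than $(O,0)$ is singular.

For $r>R\lambda$, we have $|\cJ(f+u)|\leq C(\lambda/r)^{w_0}+o(1)$ as $(r,t)\to(0,0)$. Since $\lambda=o(\sqrt\tau)$, the Type I rescalings converge to $\cC$ in $C^1$ on compact annuli. The region $\{r\leq a\sqrt\tau\}$ has volume at most $C(a\sqrt\tau)^n$. Hence every Type I blowup is $\cC$.

Fix $M$. On $\{r\leq M\lambda\}$, the functions $\lambda^{-2}\chi_\lambda V$ and $\lambda^{-2}u$ tend to zero in $C^{2,1/2}$ at scale $\lambda$, and $Z=0$ for $t$ close to $0$. Also $\lambda\lambda'\to0$, so $\lambda$ is asymptotically constant on time intervals of length $O(\lambda^2)$. Thus the flows rescaled by $\lambda(t)^{-1}$ converge smoothly to $N$ on this region.

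Outside this region, $\lambda|A|\leq C/M+o(1)$. Since $N$ is not flat, $\lambda\sup|A|\to\max_N|A|$, and the maximum of $|A|$ is attained only where $r\leq C\lambda$. So every Type II blowup is a translated and dilated copy of $N$.
\end{proof}

For the converse in Theorem \ref{thm-local}, take a loop in a Type II blowup of a rational flow, with scaling factors $A_i\to\infty$. It is the limit of rescalings of loops in $L_{t_i}$. The periods of $\alpha$ on these loops are $O(A_i^{-2})$. They lie in a discrete group, which is independent of time for a graded flow, so they vanish for large $i$. Hence the blowup is exact.

\subsection{The Mean Curvature}

\begin{proposition}\label{prop-H}
In the local case, and in the global case with $K\geq4/w_0$,
\[ |\theta|\leq C\Lambda^\delta r,\qquad|\vec H|\leq C\Lambda^{\delta/2}. \]
\end{proposition}
\begin{proof}
On $\{r\geq\sqrt\lambda\}$ we have $\Lambda\leq Cr^2$ and $\theta=\partial_t(f+u)$. So by (\ref{eq-phibounds}) and Propositions \ref{prop-outer} and \ref{prop-error},
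\[ |\theta|\lesssim\Lambda^{3w_0/4}r^{2-w_0}+\Lambda^{2+2\delta}r^{-2}. \]
This gives $|\theta|\leq C\Lambda^\delta r$ on this region. It also gives $|\theta|\leq C\lambda^{1+\delta}$ on $\{r=\sqrt\lambda\}$, where $\Lambda$ and $\lambda$ are comparable.

On $\{r\leq\sqrt\lambda\}$, choose $C_1$ such that $|\mathbf x|^2\leq C_1\lambda$. Along the flow near $O$ we have $(\partial_t-\Delta)|\mathbf x|^2\leq-n$. Hence $b:=\lambda^\delta(2C_1\lambda-|\mathbf x|^2)$ satisfies
\[ (\partial_t-\Delta)b\geq\lambda^\delta(n-C|\lambda'|)>0 \]
for $t$ close to $0$. Since $\theta$ solves the heat equation, the maximum principle gives $|\theta|\leq Cb\leq C\lambda^{1+\delta}\leq C\Lambda^\delta r$ here too.

Finally, the gradient estimate for $\theta$ on the cylinders gives $|\vec H|=|\nabla\theta|\leq C\Lambda^\delta r/s\leq C\Lambda^{\delta/2}$.
\end{proof}

In the global case $\Lambda$ is bounded. In the local case $\Lambda=\lambda\leq\lambda_k$ on $I_k$, while $\tau$ is comparable to $1/k$, so $\Lambda$ decays faster than any power of $\tau$. This completes the proofs of Theorems \ref{thm-local} and \ref{thm-global}.

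\section{Examples}\label{sec-ex}

We first describe classes of commensurable special Lagrangians in dimension $n\geq3$. We then turn to surfaces, and prove Theorems \ref{thm-surfaces} and \ref{thm-nonunique}.

\subsection{Dimension at Least Three}

\begin{example}[Negative rate]
If $N$ is exact with rate $\mu<0$, then on each end $\varphi$ is a constant plus $O(r^\mu)$. So $W\subset\{2\}$, and every $K\in\{1,\frac32,2,\ldots\}$ is admissible.

For instance, let $\cC_0\subset\C^n$, $n\geq3$, be any special Lagrangian cone with smooth connected link $\Sigma_0$. The special Lagrangian
\[ \{z\sigma\ :\ \sigma\in\Sigma_0,\ \operatorname{Im}z^n=1,\ 0<\arg z<\pi/n\} \]
(see \cite{Haskins}) has rate $2-n$. It is exact, as $\alpha$ restricts to $\frac12|z|^2d\arg z$. So $\cC_0\cup e^{i\pi/n}\cC_0$ is a Type I blowup of a closed LMCF with bounded mean curvature in every Calabi-Yau $n$-fold. The models of \cite{MW,SS1} are those with $\Sigma_0$ homogeneous.
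\end{example}

\begin{example}[Planar ends]
Let $n\geq3$, and let $N$ be exact with each end asymptotic to a plane. The planes need not be transverse, or even distinct. On each end, the equation for $\varphi$ involves only $\nabla^2\varphi$.

The leading term $\varphi_w$ on an end is harmonic, by (\ref{eq-angle}). A harmonic element of $\cP_b$ on $\R^n\setminus\{0\}$, with $0\leq b<2$, is linear or constant. Subtracting it does not change the equation, so we may repeat the argument. Hence $W\subset\{1,2\}$, there are no logarithms, and every integer $K\geq1$ is admissible. This covers all Lawlor necks, and the exact examples among Pacini's special Lagrangians with many planar ends \cite{Pacini}.
\end{example}

\subsection{The Classification in $\C^2$}

Put $z=x_1+ix_2$ and $v=y_1-iy_2$. The special Lagrangians in $\C^2$ are the holomorphic curves in the coordinates $(z,v)$. Such a curve is exact if and only if $\operatorname{Re}(v\,dz)$ is exact on it.

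\begin{proof}[Proof of Theorem \ref{thm-surfaces}]
Let $N$ be a special Lagrangian Type II blowup of an exact flow. Then $N$ is exact and complete, and has quadratic area growth by the local monotonicity formula. As a complete minimal surface with locally finite area, it is properly immersed. An analytic curve with quadratic area growth is algebraic \cite{Stoll}. Thus $N$ is a finite unbranched cover of the normalisation of an affine algebraic curve, and so is algebraic in our sense.

Conversely, let $N$ be exact and algebraic. After a rotation in $\mathrm{SU}(2)$, any given end has a convergent parametrisation
\[ z=\xi^m,\qquad v=\sum_{j<m}a_j\xi^j,\qquad|\xi|\text{ large}. \]
This is a graph over the $m$-fold cover of a plane, with rate $2-1/m$. So $N$ is asymptotically conical, and Theorem \ref{thm-local} applies.

The potential of the end is $\varphi=\operatorname{Re}\int v\,dz$. Its exponents are rational, and it contains a logarithm only if $v\,dz$ has a residue at that end. If there is only one end, the residue vanishes by the residue theorem, and Theorem \ref{thm-global} applies.

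For examples of genus $g\geq1$, let $p$ be a polynomial of degree $2g+1$ with simple roots. The curve $\{Y^2=p(X)\}$ has genus $g$ and one end. Map it to $\C^2$ by
\[ (z,v)=(Yp'(X),\,X). \]
This is a proper immersion, since $dv\neq0$ where $Y\neq0$, and $dz\neq0$ where $Y=0$. It is exact, since $v\,dz=d(zv-\frac23Y^3)$. The curves $N_a$ below are examples of genus zero.
\end{proof}

In the resulting closed flows of genus $g\geq1$ models, $g$ handles vanish at a single point, and the Type I blowup is a plane of multiplicity $6g+1$. Theorem \ref{thm-local} also applies to the exact Lawlor necks in $\C^2$, and gives neck pinches in a ball with $\vec H\to0$. By contrast, $\vec H$ is unbounded at the nondegenerate neck pinches of \cite{Sz}, by Lotay-Oliveira \cite{LO2}.

\subsection{A Singularity with Many Type II Blowups}

\begin{proof}[Proof of Theorem \ref{thm-nonunique}]
For $a\in[0,1]$, let $N_a:=\{z=v^3+av\}$. These surfaces are simply connected, hence exact. Each has one end, asymptotic to the triple cover $\cC$ of the plane $\{v=0\}$. The curvature of $N_a$ vanishes only at the origin. The angle between the tangent plane there and the asymptotic plane determines $a$, so no two of the $N_a$ are similar.

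Their potentials are
\[ \varphi^a=\operatorname{Re}\big(\tfrac34v^4+\tfrac a2v^2\big)=\operatorname{Re}\big(\tfrac34z^{4/3}-\tfrac a2z^{2/3}\big)+\tfrac{a^2}{6}+O(r^{-2/3}), \]
and the estimate for the remainder may be differentiated in $a$. Parametrise the $N_a$ by a fixed manifold, smoothly in $a$, using $\Psi_\cC(d\varphi^a)$ on the end. Choose the maps $\Psi_{N_a}$ smoothly in $a$ as well.

Let $(a_k)$ be a dense sequence in $[0,1]$, and set
\[ a(t):=a_k+(a_{k+1}-a_k)\,\zeta(k^2(t-t_k))\qquad\text{on }I_k. \]
We run the local construction with $\lambda(t)N_{a(t)}$ in place of $\lambda(t)N$. The time dependence of $a$ enters in three places.
\begin{itemize}
\item The terms $\varphi^a_w$ are polynomial in $a$, and $a(t)\in\cG(0,0)$. So $\varphi^{a(t)}_{w,\lambda}\in\cG(w,b)$ for $b<2-w$, and Proposition \ref{prop-outer} holds with the same proof.
\item Time derivatives of $\varphi_\lambda$, $\varphi_{*,\lambda}$ and $q$ gain terms with factors $a'$ and $a''$. These grow polynomially in $k$, so they obey the bounds we used for $\ell'$ and $\ell''$.
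\item The velocity potential (\ref{eq-innervel}) gains the term $\lambda^2a'B_1(a,\lambda^{-2}du)$. Here $B_1$ is the Hamiltonian of $\partial_a\Psi_{N_a}$, normalised to equal $\partial_a\varphi^a$ over the end. It exists because $N_a$ is simply connected and has one end. This term obeys the bounds we used for the term in $\lambda\lambda'$.
\end{itemize}
Moreover $a$ is constant during the pauses, and the constants in Lemmas \ref{lem-barrier} and \ref{lem-damp} are uniform for $a\in[0,1]$. So the arguments of \S\ref{sec-approx}--\S\ref{sec-sing} apply.

They give an exact, almost-calibrated flow in the unit ball, singular only at $(O,0)$, with unique Type I blowup $\cC$. As $t\to0$, the rescalings $\lambda(t)^{-1}L_t$ become arbitrarily close to $N_{a(t)}$, and the curvature is maximal at distance $O(\lambda)$ from $O$. Blowing up at subsequences of the times $t_k$, we obtain every $N_a$, up to translation and dilation.
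\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ghosh} S. Ghosh. Fredholm theorems for parabolic operators over a b-fibration. arXiv:2611.36262.
\bibitem{Haskins} M. Haskins. Special Lagrangian cones. \emph{Amer. J. Math.} 126, 2004.
\bibitem{Jones} B. F. Jones, Jr. A fundamental solution for the heat equation which is supported in a strip. \emph{J. Math. Anal. Appl.} 60, 1977.
\bibitem{JoyceI} D. Joyce. Special Lagrangian submanifolds with isolated conical singularities. I. Regularity. \emph{Ann. Global Anal. Geom.} 25, 2004.
\bibitem{Joyce} D. Joyce. Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow. \emph{EMS Surv. Math. Sci.} 2, 2015.
\bibitem{LR} G. Lebeau and L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20, 1995.
\bibitem{LS} Y. Li and G. Sz\'ekelyhidi. Singularity formations in Lagrangian mean curvature flow. arXiv:2410.22172.
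\bibitem{Lieberman} G. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.
\bibitem{Littman} W. Littman. Boundary control theory for hyperbolic and parabolic partial differential equations with constant coefficients. \emph{Ann. Scuola Norm. Sup. Pisa} 5, 1978.
\bibitem{LO} J. D. Lotay and G. Oliveira. Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry. arXiv:2305.05744.
\bibitem{LO2} J. D. Lotay and G. Oliveira. The mean curvature blows up at nondegenerate neck pinch singularities of Lagrangian mean curvature flow. arXiv:2609.31343.
\bibitem{MW} J. Madnick and A. Wood. Cohomogeneity-one Lagrangian mean curvature flow. arXiv:2208.01574.
\bibitem{MRR} P. Martin, L. Rosier and P. Rouchon. Null controllability of the heat equation using flatness. \emph{Automatica} 50, 2014.
\bibitem{MS} J. H. Michael and L. M. Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.} 26, 1973.
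\bibitem{Neves} A. Neves. Singularities of Lagrangian mean curvature flow: zero-Maslov class case. \emph{Invent. Math.} 168, 2007.
\bibitem{Pacini} T. Pacini. Special Lagrangian conifolds, II: gluing constructions in $\C^m$. \emph{Proc. Lond. Math. Soc.} 107, 2013.
\bibitem{Smoczyk} K. Smoczyk. A canonical way to deform a Lagrangian submanifold. arXiv:dg-ga/9605005.
\bibitem{SS1} M. Stolarski and W.-B. Su. Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics. arXiv:2607.03152.
\bibitem{SS2} M. Stolarski and W.-B. Su. Existence of Lagrangian mean curvature flow singularities with bounded mean curvature. arXiv:2611.06248.
\bibitem{Stoll} W. Stoll. The growth of the area of a transcendental analytic set. I, II. \emph{Math. Ann.} 156, 1964.
\bibitem{STW} W.-B. Su, C.-J. Tsai and A. Wood. Infinite-time singularities of the Lagrangian mean curvature flow. Preprint, 2024.
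\bibitem{Sz} G. Sz\'ekelyhidi. Generic neck pinch singularities along 2D Lagrangian mean curvature flow. arXiv:2602.15771.
\bibitem{TY} R. P. Thomas and S.-T. Yau. Special Lagrangians, stable bundles and mean curvature flow. \emph{Comm. Anal. Geom.} 10, 2002.
\bibitem{Vel} J. J. L. Vel\'azquez. Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow. \emph{Ann. Scuola Norm. Sup. Pisa} 21, 1994.
\bibitem{Weinstein} A. Weinstein. Symplectic manifolds and their Lagrangian submanifolds. \emph{Adv. Math.} 6, 1971.
\bibitem{Wood} A. Wood. Singularities of equivariant Lagrangian mean curvature flow. arXiv:1910.06122.
\end{thebibliography}

\end{document}
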